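# The Dimension of the Set of Atypical Quadratic Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** The real quadratic maps without a physical measure form a parameter set of Hausdorff dimension exactly $1/4$. The upper bound rests on a geometrical condition for the existence of absolutely continuous invariant probability measures. This condition allows infinitely many long central cascades, and its exponent is optimal.

## 1. Introduction

A description of typical dynamical systems leaves out a parameter set of measure zero, and one would like to know how large that set really is. We answer this question for physical measures in the quadratic family
$$f_c(x)=x^2+c,\qquad c\in[-2,1/4],$$
where $f_c$ acts on the interval of points with bounded orbit. A probability measure is *physical* if it is the limit of the averages $\frac1n\sum_{i<n}\delta_{f_c^i(x)}$ for a set of $x$ of positive Lebesgue measure. That set then has full measure, [BL].

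As in the work of Martens and Nowicki [MN], we divide the parameters into three classes:
$$\mathcal P=\{c\mid f_c\text{ has an attracting or neutral cycle}\},\qquad \mathcal R=\{c\mid f_c\text{ is infinitely renormalizable}\},$$
and the remainder $\mathcal I$. Let $\mathcal M\subset\mathcal I$ consist of the maps with an absolutely continuous invariant probability measure. Every map in $\mathcal P\cup\mathcal R\cup\mathcal M$ has a physical measure. So the set
$$\mathcal E=\{c\mid f_c\text{ has no physical measure}\}$$
lies in $\mathcal I\setminus\mathcal M$.

**Theorem ([MN], [L3], [L4]).** *The sets $\mathcal I\setminus\mathcal M$ and $\mathcal R$ have Lebesgue measure zero.*

Almost every map in $\mathcal I$ is even Collet–Eckmann, [AM]. On the other hand, Johnson [Jo] showed that $\mathcal I\setminus\mathcal M$ is not empty, and Hofbauer and Keller [HK] showed the same for $\mathcal E$. Bruin [Br] studied examples built from almost saddle-node bifurcations. To our knowledge, the published upper bounds on these two sets do not estimate their dimension.

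**Theorem A.** $\quad\dim_H\mathcal E=\dim_H(\mathcal I\setminus\mathcal M)=\dfrac14.$

The main point is the upper bound. Since $\dim_H\mathcal R\ge1/2$, [L5], it has the following consequence.

**Corollary.** *The complement of $\mathcal P\cup\mathcal M$ has the same Hausdorff dimension as $\mathcal R$.*

To prove Theorem A we need a criterion for $c\in\mathcal M$ which loses nothing in the exponent. Maps in $\mathcal I$ with a non-recurrent critical point belong to $\mathcal M$, [Mi]. In the recurrent case let $I_0\supset I_1\supset\cdots$ be the real trace of the principal nest of the last renormalization, [L2]. Thus $I_{n+1}$ is the central domain of the first return map to $I_n$. Cutting the nest after each non-central return divides it into *cascades*
$$T_k=T_k^0\supset T_k^1\supset\dots\supset T_k^{m_k}=T_{k+1},\qquad m_k\ge1.$$
Throughout the $k$-th cascade the central branch is the same iterate $g_k=f^{q_k}$, and $g_k(0)\in T_k^{m_k-1}\setminus T_k^{m_k}$. The cascade is *high* if $0\in g_k(T_k^1)$ and *low* otherwise. Put
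$$\lambda_k=|Df^{q_k-1}(c)|,\qquad \tau_k=\begin{cases}m_k&\text{for a low cascade,}\\ 2^{m_k}&\text{for a high cascade.}\end{cases}$$

**Theorem B.** *Let $c\in\mathcal I$ have a recurrent critical point. If*
$$\limsup_{k\to\infty}\frac{\log(\tau_1\cdots\tau_k)}{\log\lambda_k}<1,$$
*then $c\in\mathcal M$. The bound $1$ cannot be replaced by a larger number.*

The criterion of [MN] requires summable scaling factors, and that of [BSS] requires large derivatives along the critical orbit. Both fail if, infinitely often, $g_k$ almost has an invariant interval. Theorem B is designed for that situation. For a special class of combinatorics the existence question is also studied in [O].

Here is the heuristic reason for the value $1/4$. There are about $\lambda$ renormalization windows of length $\lambda^{-2}$ in which the return map is almost quadratic, compare [HO]. A parameter at relative distance $\epsilon$ from such a window has an interval of length $\lambda^{-1}$ which traps orbits for $\epsilon^{-1/2}$ returns. The trap dominates the statistics when $\epsilon<\lambda^{-2}$. This gives $\lambda$ parameter intervals of length $\lambda^{-4}$. The difficulty is to show that many weaker traps, acting together, cannot do better.

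Sections 2 and 3 describe the geometry of one map, and Section 4 proves the criterion. Sections 5 and 6 show that the criterion holds outside a set of dimension $1/4$. Section 7 gives the lower bound and the sharpness of Theorem B. We use Lyubich's decay of geometry and his parapuzzle, so the proof is restricted to critical exponent two.

**Conjecture.** *In every analytic one-parameter family of S-unimodal maps with quadratic critical point and non-constant kneading sequence, the parameters without a physical measure have Hausdorff dimension at most $1/4$.*

Standard tools, and the conventions for $C$, $C_M$, $C_f$, $o(1)$ and $\eta$, are collected in the Appendix.

## 2. Central Cascades

In Sections 2–5 we fix $f=f_c$ with $c\in\mathcal I$ and recurrent critical point. All statements concern large $k$. Write $B_\delta=(-\delta,\delta)$, $T_k=B_{t_k}$ and $V_k=T_k^1=B_{v_k}$. The decay of geometry, [L1], [L2], says that for some $\gamma>0$
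$$t_{k+1}\le v_k\le C_fe^{-\gamma k}t_k.\tag{2.1}$$

For $1\le i<m_k$ the map $g_k$ sends each component of $T_k^i\setminus T_k^{i+1}$ diffeomorphically onto a component of $T_k^{i-1}\setminus T_k^i$. In particular it moves every point of $V_k\setminus T_{k+1}$ away from $0$. Let $R_k$ be the first return map to $T_k$. Following [L2], define
$$G_k=R_k\circ g_k^i\quad\text{on }T_k^i\setminus T_k^{i+1},\qquad 0\le i<m_k.$$
Each branch of $G_k$ is a diffeomorphism onto $T_k$, and $g_{k+1}=G_k^n\circ g_k$ for some $n\ge1$.

Hence $h_k=f^{q_k-1}$ maps a neighborhood of $c$, not containing $c+t_k^2$, diffeomorphically onto $T_{k-1}$. The Koebe Lemma gives
$$\lambda_kt_k^2\ge t_{k-1}/5.\tag{2.2}$$
Put $s_k=\log\lambda_k$. By (2.1) and (2.2), $\lambda_kt_k\to\infty$ and $k^2\le C_fs_k$.

Let $\Lambda_k=Dh_k(c)$ and $a_k=\Lambda_kg_k(0)$. By the Koebe Lemma, in the coordinate $z=\Lambda_kx$ the map $g_k|V_k$ becomes
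$$\tilde g_k(z)=a_k+z^2(1+o(1)).$$
For bounded $a_k$ it is $C^2$-close to $z^2+a_k$ on bounded sets. The orbit of $0$ escapes, so there are two possibilities.

- In a low cascade $a_k\ge1/4-o(1)$ and $\tilde g_k(z)>z$.
- In a high cascade $a_k\le-2+o(1)$. For bounded $a_k$ we have $|a_k|>\beta_k$, where $\beta_k$ is the positive fixed point of $\tilde g_k$.

If $|a_k|\le3$, let $\epsilon_k$ be the smaller of $1$ and, respectively, $\min(\tilde g_k(z)-z)$ or $|a_k|-\beta_k$. Otherwise let $\epsilon_k=1$. Put $N_k=\epsilon_k^{-1/2}$ for low cascades and $N_k=1$ for high ones, and
$$E_k=\sum_{j\le k}\tfrac12\log\frac1{\epsilon_j},\qquad P_k=\sum_{j\le k}\log N_j .$$
In the low case $m_k\ge\epsilon_k^{-1/2}/C$. In the high case $(4+o(1))^{m_k}\ge1/(C\epsilon_k)$ as $\epsilon_k\to0$. So the hypothesis of Theorem B implies
$$\limsup E_k/s_k<1,\tag{2.3}$$
and this is the condition we will use.

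Let $d_k$ be the distance from $0$ to $\bigcup_{0<i<q_k}f^i(V_k)$, and put $\Omega_k=\lambda_kd_k$. Then $t_k\le d_k\le|g_{k-1}(0)|$, and by the Koebe Lemma
$$|f^i(V_k)|\le C\,\frac{t_k}{t_{k-1}}\operatorname{dist}(0,f^i(V_k)),\qquad0<i<q_k.\tag{2.4}$$
Call $b\ge t_k$ *admissible* at level $k$ if the following holds for every non-central branch $f^r:U\to T_k$ of $R_k$: the pullbacks $U_0\supset U,U_1,\dots,U_r=B_b$ satisfy $U_0\subset T_k\setminus V_k$ and $U_i\cap T_k=\emptyset$ for $0<i<r$.

**Lemma 2.1.** *The number $d_k$ is admissible at level $k$.*

*Proof.* At positive times the orbit of $\partial T_k$ stays outside $T_{k-1}^{m_{k-1}-1}\supset B_{d_k}$. So no $U_i$ with $i<r$ meets $\partial T_k$. The orbit of $\partial V_k$ can be in $B_{d_k}$ at a positive time only at time $q_k$. So if $U_0$ meets $\partial V_k$, then $r=q_k$ and $f(U_0)$ lies in the interval which $h_k$ maps onto $T_{k-1}$. This would give $U\subset V_k$. ∎ (Lemma 2.1)

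Let $b$ be admissible. Every branch of $G_k^l$, $l\ge1$, then extends to a diffeomorphism from an interval $\hat U\subset T_k$ onto $B_b$, and the iterates of $\hat U$ before the last one avoid $T_{k+1}$. Apply the Schwarz Lemma to $f(\hat U)\subset(c,c+b^2)$. This gives
$$|DG_k^l(x)|\ge\frac b{|x|}\cdot\frac{b^2-G_k^l(x)^2}{b^2-x^2},\qquad x\in\hat U.\tag{2.5}$$

**Lemma 2.2.** *Let $n<n'$ be consecutive closest return times of $0$, and let $d=\min_{0<i<n}|f^i(0)|$. Then $f^{n'-n}$ maps a neighborhood of $f^n(0)$ diffeomorphically onto an interval containing $B_{d/2}$.*

*Proof.* Let $q_k\le n<q_{k+1}$. Since $g_k$ moves points outwards, both returns belong to the $G_k$-orbit of $g_k(0)$. Use Lemma 2.1 and (2.4). ∎ (Lemma 2.2)

Part 1 of the next lemma is a real form of Lyubich's monotonicity of the asymmetric modulus, [L1], [L2]. Part 2 says that an almost saddle-node doubles this modulus.

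**Lemma 2.3.** *Let $b$ be admissible at level $k$.*

1) *$\Omega_{k+1}\ge(1-Ct_{k+1}/t_k)\,\lambda_kb$.*
2) *If $0<a_k\le3$, then some $b'\le b$ which is admissible at level $k+1$ satisfies $\lambda_{k+1}b'\ge(\lambda_kb)^2/C$.*

*Proof.* Let $x_0=g_k(0),x_1,\dots,x_n=g_{k+1}(0)$ be the $G_k$-orbit, and let $X=|DG_k^n(x_0)|=\lambda_{k+1}/\lambda_k$. Choose $i<n$ with $|x_i|$ minimal. Apply (2.5) before and after $x_i$. Since $|x_n|<|x_0|<b$, we get $X\ge b/|x_i|$. Together with (2.4) this proves 1).

For 2), let $n_0=q_{k+1}-q_k$. Consider the extended branches $G_k^l=f^j:\hat U\to B_b$ with $l\ge1$, $j<n_0$ and $x_0\in\hat U$. Let $2b'$ be the minimum of $b$ and the numbers $|f^j(x_0)|$ for these branches. We claim that $Xb'\ge b^2/(C|x_0|)$, which is the required inequality.

If $b'\ge b/4$ the claim follows from (2.5). Otherwise take $j$ with $|f^j(x_0)|=2b'$. Then $|Df^j(x_0)|\ge\frac34b/|x_0|$ by (2.5). The remaining iterate maps a neighborhood of $f^j(x_0)$, not containing $0$, onto $B_b$. By the Koebe Lemma its derivative is at least $b/(Cb')$. The claim follows.

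If $b'\le t_{k+1}$ we replace it by $t_{k+1}$. Otherwise we must check admissibility. The cascade is low, so a non-central branch of $R_{k+1}$ has the form $G_k^l\circ g_k$ with $l\ge1$. Write $G_k^l=f^j:\hat U\to B_b$, and let $U'\subset\hat U$ be the preimage of $B_{b'}$. It suffices to show that $U'$ misses $g_k(\overline V_{k+1})$. Suppose it does not.

- If $j>n_0$, an early iterate of $\hat U$ meets $T_{k+1}$, which is impossible.
- If $j=n_0$, the branch is the central one.
- If $j<n_0$, then (2.4) gives $f^jg_k(\overline V_{k+1})\subset B_{2b'}$. So $x_0\in\hat U$ and $|f^j(x_0)|<2b'$, contrary to the definition of $b'$.

∎ (Lemma 2.3)

**Corollary 2.4.** *Let $p(k)$ be the number of $j<k$ with $0<a_j\le3$. Then*
$$s_k\ge2^{p(k)}/C_f\qquad\text{and}\qquad\log(\lambda_kt_k)\ge\sqrt{s_k}/C_f .$$

*Proof.* The first estimate follows by iterating Lemma 2.3, because $\sum t_{k+1}/t_k<\infty$ and $\Omega_k\to\infty$. By (2.2) and Lemma 2.3 we have $t_{j-1}/t_j\le5\Omega_j\le C_f\Omega_k$ for $j\le k$. With (2.1) this gives $s_k\le C_fk\log\Omega_k\le C_f(\log\Omega_k)^2$. Finally $\Omega_k\le\lambda_kt_{k-1}\le5(\lambda_kt_k)^2$. ∎ (Corollary 2.4)

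## 3. Good Scales

Fix a large number $M$ and let $K=e^M$. A scale $\delta$ is *good* if every component of $f^{-n}(B_{K\delta})$, $n\ge1$, which meets $B_{K\delta}$ has length at most $\delta/K$. This is a form of Rivera-Letelier's backward contraction, [RL], [BRSS].

**Lemma 3.1.** *There is $K_1=K_1(M)\ge K$ such that every small $\delta$ is good, unless for some $k$ we have $|a_k|\le K_1$ and $K_1^{-1}<\lambda_k\delta<K_1$.*

*Proof.* Write $I_n=B_{\rho_n}$ and let $\rho_{n+1}\le\rho\le\rho_n/2$. Let $J$ be a component of $f^{-j}(B_\rho)$, $j\ge1$, meeting $B_\rho$. We claim that
$$|J|\le C\rho\sqrt{\rho/\rho_n}.$$
Let $\hat J\subset I_n$ be the corresponding pullback of $I_n$. Let $i\ge1$ be the first time with $f^i(\hat J)\subset I_{n+1}$, or $i=j$ if there is none before $j$. Then $f^i(J)\subset B_\rho$, and $I_n$ pulls back diffeomorphically from time $i$ to time $1$.

If $\hat J\not\subset I_{n+1}$, this pullback continues diffeomorphically to time $0$ and omits $0$. The Schwarz Lemma then gives $|J|\le C\rho^2/\rho_n$. If $\hat J\subset I_{n+1}$, the pullback at time $1$ omits $c+\rho_{n+1}^2$, and so $|f(J)|\le C\rho_{n+1}^2\rho/\rho_n$. This proves the claim.

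Now let $\rho_{n+1}\le K\delta<\rho_n$. Apply the claim to $\rho=K\delta$, and also, one level up, to $\rho=\rho_n$. We see that $\delta$ is good unless both $\delta/\rho_n$ and $\rho_n/\rho_{n-1}$ exceed $1/C_M$. In that case write $I_{n-1}=T_k^i$ with $i<m_k$. Then $1/5\le|a_k|\le\lambda_k\rho_{n-1}$ and $(\lambda_k\rho_n)^2\le3\lambda_k\rho_{n-1}$. Hence $\lambda_k\rho_{n-1}\le C_M$. ∎ (Lemma 3.1)

Call $k$ *singular* if $|a_k|\le K_1$. For singular $k$, let $\delta_k^+$ be the smallest integer power of $M$ above $K_1^2/\lambda_k$, and $\delta_k^-$ the largest one below $1/(K_1\lambda_k)$.

The *ladder* consists of all small powers of $M$, except those strictly between some $\delta_k^-$ and $\delta_k^+$. All its scales are good. A step $\delta\to\delta'$ down the ladder is either *regular*, with $\delta'=\delta/M$, or *singular*, of the form $\delta_k^+\to\delta_k^-$. By (2.5), $\lambda_{k+1}/\lambda_k\ge t_k/|g_k(0)|\to\infty$ along singular levels. So the number of regular steps between two singular ones tends to infinity.

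Let $\delta$ be good, and let $x\in B_\delta$ have first return time $n(x)$ to $B_\delta$. Let $\phi_x$ be the inverse branch of $f^{n(x)-1}$ which takes $f^{n(x)}(x)$ to $f(x)$. None of the intermediate pullbacks of $B_{K\delta}$ contains $0$, since each contains a point outside $B_\delta$. So $\phi_x$ is univalent on the disc $\mathbb D_{K\delta}$. The pullback around $x$ has length at most $\delta/K$, and therefore
$$|\phi_x'|\le C\delta/K^2\quad\text{on }\mathbb D_{K\delta/2}.\tag{3.1}$$

For singular $k$ we call $B_{\delta_k^+}$ the *box* of level $k$. Its radius in the coordinate $z$ is $Q=\lambda_k\delta_k^+\le C_M$. A return to the box is *short* if it is given by $g_k$, and *long* otherwise. A long return has the form $G_k^l\circ g_k$ with $l\ge1$. So by (2.5)
$$|\phi_x'(0)|=o(\delta_k^+)\quad\text{and}\quad(\lambda_kx)^2\ge Q/2\qquad\text{for long returns.}\tag{3.2}$$

Consider a string of short returns outside $B_{\delta_k^-}$. In the low case it has length at most $C_MN_k$, it is followed by a long return, and it is described by the Channel Lemma of the Appendix. In the high case it expands exponentially, with constants depending only on $M$. Indeed, the maps $z^2+a$ with $-K_1\le a\le-2$ are uniformly hyperbolic away from $0$, and this persists under perturbation.

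The *hole* $H_k$ is $B_{|g_k(0)|}$ in the low case and $\{x\in V_k\mid\tilde g_k(\Lambda_kx)<-\beta_k\}$ in the high case. An orbit which stays in the box under $g_k$ visits the hole at most once. Let $\delta_k^*\le\delta_k^-$ be the largest power of $M$ with $B_{\delta_k^*}\subset H_k$. Up to factors $C_M$, both $|H_k|$ and $\delta_k^*$ equal $N_k\sqrt{\epsilon_k}/\lambda_k$. For $x$ in the box, let $\ell(x)$ be the least $\ell$ with $g_k^\ell(x)$ outside the box.

**Lemma 3.2.** *Let $k$ be singular.*

1) *Consider the map $x\mapsto g_k^{\ell(x)-1}(x)$ of the box, and the first landing map of $g_k$ from the box to the hole. Under either map, a set of relative measure $\sigma$ has a preimage of relative measure at most $C_M\sqrt\sigma$.*
2) *The set $\{\ell>n\}$ has relative measure at most $C_M\exp(-n\sqrt{\epsilon_k}/C_M)$.*
3) *If $l\ge1$ and $|G_k^l(g_k(0))|\le t_k/2$, then $|DG_k^l(g_k(0))|\ge t_k/(C_M\lambda_k\delta_k^{*2})$. In particular $\lambda_{k+1}\delta_k^*\to\infty$.*

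*Proof.* 1) Under $\tilde g_k$, the fundamental intervals in $[a_k,Q)$ (low case) or in $(\beta_k,Q)$ (high case) are mapped into the last one with bounded distortion. In the high case almost every point of $(-\beta_k,\beta_k)$ lands in the hole. The landing branches extend onto $(-\beta_k,\beta_k)$, so they too have bounded distortion. The single fold at $0$ accounts for the square root.

2) In the low case $\ell\le C_MN_k$. In the high case with $\epsilon_k$ bounded below, use hyperbolicity. For small $\epsilon_k$, let $\alpha$ be the negative fixed point of $\tilde g_k$. Consider the first return map to $(\alpha,-\alpha)$ outside the hole. Its iterated branches extend onto $(-\beta_k,\beta_k)$, and its return time has a uniform exponential tail. Each return hits the hole with conditional probability at least $\sqrt{\epsilon_k}/C$. So the landing time has an exponential tail with rate $\sqrt{\epsilon_k}/C$. The time from the hole to the exit is at most $C\log(1/\epsilon_k)$, up to a uniform exponential tail.

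3) The domain of the branch lies in a component of $T_k^{m_k-1}\setminus T_k^{m_k}$. In the coordinate $z$ this component has length at most $C_M$ in the low case and $C_M\epsilon_k$ in the high case. Apply the Koebe Lemma. ∎ (Lemma 3.2)

**Lemma 3.3.** *For singular $k$ we have $q_k\le\exp(P_{k-1}+\eta s_k)$.*

*Proof.* For $x\in B_\delta$ put $w_\delta(x)=\log(\delta\,|Df^{n(x)-1}(f(x))|)$. By (3.1), $w_\delta\ge M$. Let $A(\delta)=\sup_xn(x)/w_\delta(x)$, which is finite by Mañé's Theorem. A return to $B_{\delta'}$ is a string of returns to $B_\delta$, starting at points $x=x_0,x_1,\dots$.

In a regular step the chain rule gives
$$w_{\delta'}(x)\ge\sum(w_\delta(x_i)-\log M)\ge\tfrac12\sum w_\delta(x_i).$$
So $A(\delta')\le2A(\delta)$.

In a singular step, a short return has $w_\delta\le C_M$, and a long one has $w_\delta\to\infty$ by (3.2). A maximal string of short returns has derivative at least $1/C_M$, and in the high case this derivative grows exponentially with its length. Hence $\sum w_\delta(x_i)\le C_MN_kw_{\delta'}(x)$, and $A(\delta')\le C_MN_kA(\delta)$.

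Above $\delta_k^+$ there are at most $s_k/\log M$ regular steps and $k=o(s_k)$ singular ones. Finally $q_k\le A(\delta_k^+)\log Q$. ∎ (Lemma 3.3)

## 4. Invariant Measures

In this section we prove the first assertion of Theorem B. As in [BSS] and [BRSS], orbits are decomposed at the last critical pullback. The new point is to discount the time spent in traps. Fix $0<\theta<1$ with $\limsup E_k/s_k<\theta$, and take $M$ large.

Choose a small ladder scale $\delta_0$. If there are infinitely many singular levels, take $\delta_0=\delta_k^*$ for a large one. Let $\mathcal B$ be the decreasing list of intervals $B_\delta$, $\delta\le\delta_0$ in the ladder, with one change: each box is followed by its hole $H_k$ and then by $B_{\delta_k^*}$. By Lemma 3.2(3), the number of regular steps between successive boxes still tends to infinity. For $B\in\mathcal B$ put $\psi(B)=M^{-\theta j}$, where $j$ is the number of regular steps in the list before $B$.

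A *child* of a nice interval $W$ is a component $Y\ni0$ of $f^{-s}(W)$, $s\ge1$, such that none of the intermediate pullbacks contains $0$. We call $s$ its *time*.

**Lemma 4.1.** *Suppose a regular step of $\mathcal B$ starts at $\delta$. There is a nice interval $W$ with $B_{\delta/2}\subset W\subset B_\delta$ whose children $Y_1\supset Y_2\supset\cdots$ have the following properties.*

1) *$|Y_1|\le\delta/K$ and $|Y_{i+1}|\le(1-1/C)|Y_i|$.*
2) *If $\delta_k^+<\delta$, every child with time $s>q_k$ lies in $H_k$.*
3) *If $\delta_k^+<\delta\le\sqrt{t_k/\lambda_k}$, then $Y_1$ has time $q_k$ and $|Y_2|=o(\delta_k^*)$.*

*Proof.* The construction follows [RL] and [BRSS]. We show by induction on $m$ that a component $J$ of $\bigcup_{1\le n\le m}f^{-n}(B_{2\delta})$ which meets $B_{3\delta}$ has length at most $\delta/K$. Let $j\ge1$ be the first time at which $f^j(J)$ meets $B_{2\delta}$. By the inductive hypothesis $f^j(J)\subset B_{3\delta}$, and we conclude because $\delta$ is good.

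Let $W$ be the component of $B_{\delta/2}\cup\bigcup_{n\ge1}f^{-n}(B_{2\delta})$ containing $0$. At positive times the orbit of $\partial W$ avoids $B_{2\delta}$. So each return domain of $W$ lies in a pullback of $B_{2\delta}$ which is contained in $W$. By the Koebe Lemma it has bounded hyperbolic length in $W$. If $Y_i$ has time $s$, then $f^s(Y_{i+1})$ lies in such a domain. The Schwarz Lemma now gives 1).

For 2), let $Y\not\subset H_k$ be a child with time $s>q_k$. In the low case $g_k(0)\in Y$. Then the pullback at time $q_k$ meets $Y$, hence contains $Y$, a contradiction.

In the high case $Y$ contains $\partial H_k$. Let $Z$ be the interval $[-\beta_k,\beta_k]$ in the original coordinate, and let $iq_k<s\le(i+1)q_k$. The pullback at time $iq_k$ contains an endpoint of $Z$. Since $g_k(Z)\subset W$ and $W$ is nice, it contains all of $Z$. This is again a contradiction.

In 3) we have $W\subset T_k$, so $Y_1$ has time $q_k$. Let $l\ge1$ be minimal with $G_k^l(g_k(0))\in W$. The earlier returns of $0$ to $W$ are of the form $g_k^i(0)$, and for $i\ge2$ they do not give children. So Lemma 3.2(3) yields $|Y_2|^2\le C_M\delta_k^{*2}\delta/t_k$. ∎ (Lemma 4.1)

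Let $B(Y)$ be the smallest interval of $\mathcal B$ containing $Y$. An interval at which a regular step starts equals $B(Y)$ for at most $C\log M$ children. A box or a hole equals $B(Y)$ for at most $C_M$ children. This follows from 1) and 2), because a child with time at most $q_k$ has length at least $1/\lambda_k$. In the situation of 3) there is at most one such child. Summing a geometric series, we get
$$\sum_Y\psi(B(Y))\le CM^{-\theta}\log M\cdot\psi(B_{\delta/M})\quad\text{if }B_{\delta/M}\text{ is not a box.}\tag{4.1}$$

Write $x_n=f^n(x)$. A *run* of level $k$ is a maximal progression of times $n,n+q_k,n+2q_k,\dots$ at which the orbit is in the box of level $k$. Its first time is an *entry*. For $B\in\mathcal B$, the *backlog* $b_B(x,n)$ is the number of times $n'>n$ which belong to a run that starts no later than $n$ and whose box lies in $B$. Fix a large $n_0$ and define a measure on $B$ by
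$$\mu_B(A)=\frac1{n_0}\sum_{n<n_0}\int2^{-b_B(x,n)}\,1_A(x_n)\,dx.$$
Define $\nu_k$ on the box of level $k$ in the same way, but counting only entries and using the weight $2^{-b_{H_k}}$. For a measure $\mu$ on $B$ let
$$\|\mu\|=\sup_{A\subset B}\frac{\mu(A)}{\chi(|A|/|B|)},\qquad\chi(\sigma)=\Big(1+\log^+\frac1\sigma\Big)^{-2}.$$
Note that $\chi(L\sqrt\sigma)\le C(1+\log L)^2\chi(\sigma)$ for $L\ge1$.

Let $W$ and $\delta$ be as in Lemma 4.1. A visit $x_n\in W$ is *direct* if $W$ pulls back diffeomorphically to $x$. Let $\Gamma(\delta)$ be the mass of the direct visits to $B_{\delta/4}\setminus B_{\delta/8}$, normalized as above but without weights.

**Lemma 4.2.** *For every $B\in\mathcal B$ other than $B_{\delta_0}$ we have $\|\mu_B\|\le C_M\Gamma(\delta_0)\psi(B)$. The same bound holds for $\|\nu_k\|$, with $B$ the box of level $k$.*

*Proof.* Let $\mathcal A$ be the supremum of $\|\mu_B\|/\psi(B)$ over these $B$. It is finite for fixed $n_0$, because $0$ is not periodic.

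*Direct visits.* By the Koebe Lemma, they have density at most $C\Gamma(\delta)/\delta$ on $B_{\delta/4}$. Suppose a visit $x_n\in W\setminus B_{\delta/8}$ has positive backlog with respect to $B_\delta$. Then $n'<n<n'+q_k$ for two consecutive times of a run whose box lies in $W$. The interval $[0,x_{n'}]$ is mapped into $W$ by $g_k$. As $W$ is nice, it is also mapped into $W$ by $f^{n-n'}$. So the visit is not direct. It follows that $\Gamma(\delta)\le\|\mu_{B_\delta}\|$.

*Other visits.* If a visit $x_n\in A\subset B_{\delta/4}$ is not direct, then $x_{n-s}\in Y\cap f^{-s}(A)$ for some child $Y$ with time $s$. By the Koebe Lemma this set has relative measure at most $C\sqrt{|A|/\delta}$ in $Y$. If the box of level $k$ lies in $B(Y)$, then $s\le q_k$ by Lemma 4.1(2). So at most one time in $(n-s,n]$ is a visit to such a box, and
$$b_{B(Y)}(x,n-s)\le b_{B(Y)}(x,n)+1.$$

*Regular steps.* If $B=B_{\delta/M}$ is not a box, these remarks and (4.1) give
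$$\|\mu_B\|\le\frac CM\Gamma(\delta)+C\sum_Y\|\mu_{B(Y)}\|\le\frac CM\Gamma(\delta)+\tfrac14\mathcal A\psi(B).$$
For $\delta<\delta_0$ the first term is at most $CM^{\theta-1}\mathcal A\psi(B)\le\frac14\mathcal A\psi(B)$.

*Boxes.* Let $B$ be the box of level $k$. Use $W$ at the scale $\delta=M_1\delta_k^+$, where $M_1$ is a large power of $M$. An entry cannot come from the child $Y_1$, because $g_k$ maps no point of $V_k\setminus B$ into $B$. So Lemma 4.1(3) gives
$$\|\nu_k\|\le(CM_1^{\theta-1}+o(1))\,\mathcal A\psi(B).$$

The deeper boxes lie in $H_k$, so a run of level $k$ contains at most one visit to them. Let $n$ be a time of the run which is followed by $j$ further ones, and let $n'$ be the entry. Then
$$b_{H_k}(x,n')\le b_{H_k}(x,n)+1\le b_B(x,n)-j+2.$$
By Lemma 3.2(1), and since $|Dg_k|\le C_M$ on the box,
$$\|\mu_B\|\le C_M\sum_j2^{-j}(1+j)^2\|\nu_k\|,\qquad\|\mu_{H_k}\|+\|\mu_{B_{\delta_k^*}}\|\le C_M\|\nu_k\|.$$
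If $M_1$ is large and $\delta_0$ is small, all three norms are at most $\frac12\mathcal A\psi(B)$.

Altogether $\mathcal A\le C_M\Gamma(\delta_0)+\frac12\mathcal A$. ∎ (Lemma 4.2)

*Proof of Theorem B (existence).* Let $B=B_{\delta_0/M}$. We estimate the total mass of the pairs $(x,n)$ with $n<n_0$. By Mañé's Theorem, the times before the first visit to $B$ have negligible mass as $n_0\to\infty$.

If $b_B(x,n)=0$, the last visit to $B$ up to time $n$ also has zero backlog. The return time to $B$ has an exponential tail, and $\sum_l\chi(e^{-l})<\infty$. So these times have mass at most $C_f\|\mu_B\|$.

If $b_B(x,n)>0$, take the deepest level $k$ which contributes to the backlog. The entry of the corresponding run has $b_{H_k}\le1$. By Lemma 3.2(2), these times have mass at most
$$\sum_k2q_k\int\ell\,d\nu_k\le C_M\sum_kq_k\,\epsilon_k^{-1/2}\|\nu_k\|.$$
The list $\mathcal B$ skips a factor at most $C_M/(N_j\sqrt{\epsilon_j})$ at a singular level $j$. Hence
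$$\psi(B_{\delta_k^+})\le C_f\exp(-\theta s_k+E_{k-1}-P_{k-1}+\eta s_k).$$
By Lemmas 3.3 and 4.2, the sum above is at most $C_f\Gamma(\delta_0)\sum_k\exp(E_k-\theta s_k+\eta s_k)$. This series converges when $M$ is large.

Thus $\Gamma(\delta_0)\ge1/C_f$ for all large $n_0$. By the Koebe Lemma, the measures $\frac1{n_0}\sum_{n<n_0}f^n_*\mathrm{Leb}$ have density bounded below on $B_{\delta_0/4}$. Any weak limit is an invariant measure whose absolutely continuous part is non-zero, and this part is invariant. ∎ (Theorem B, existence)

## 5. Moving the Parameter

Assume now that there are infinitely many singular levels. For a ladder scale $\delta$, call $r>0$ a *radius* for $\delta$ if every branch $\phi_x$, $x\in B_\delta$, continues holomorphically to inverse branches $\phi_{x,c'}$ for $f_{c'}$ such that
$$F_x(c',\zeta)=\frac{\phi_{x,c'}(\zeta)-c'}{\delta^2}\quad\text{satisfies}\quad|F_x|\le2\ \text{ on }\mathbb D(c,r)\times\mathbb D_{4\delta}.$$
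The branch $\phi_0$ belongs to the critical point. Put
$$L(\delta)=\delta^2\,\partial_{c'}F_0(c,0),\qquad\kappa=r|L(\delta)|/\delta^2,\qquad\omega_x=|\phi_x'(0)|/\delta.$$
The function $\delta\,\partial_\zeta F_x(\cdot,0)$ is bounded and has no zeros. So the Harnack and Koebe Lemmas give
$$|F_x(c',\zeta)-F_x(c',0)|\le C\omega_x^{1/3}\quad\text{on }\mathbb D(c,r/2)\times\mathbb D_{2\delta}.\tag{5.1}$$

A *chain* of a step $\delta\to\delta'$ is a string of returns to $B_\delta$, all starting outside $B_{\delta'}$. In a singular step we also require that it ends in $B_{\delta'}$ or with a long return. Its *center* is the image of $0$ under its inverse branch.

**Lemma 5.1.** *Let $\delta\to\delta'$ be regular, and let $r$ be a radius for $\delta$ with $\kappa\le1/100$. Then $r'=4r/M^2$ is a radius for $\delta'$. The centers of all chains continue over $\mathbb D(c,r')$ with values in $\mathbb D_{2\delta}$. Moreover*
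$$|L(\delta')-L(\delta)|\le CM^2\omega_0^{1/3}\,\delta^2/r.$$

*Proof.* On $\mathbb D(c,r')$ we have $|F_0(\cdot,0)|\le CK^{-2}+4\kappa M^{-2}+CM^{-4}$. If $\phi_x\ne\phi_0$, the function $F_x(\cdot,0)-F_0(\cdot,0)$ has no zeros. Its square root is bounded by $2$ on $\mathbb D(c,r)$, so it varies by at most $C/M^2$ on $\mathbb D(c,r')$. Combining this with (3.1) and (5.1), we get
$$|F_x-(x/\delta)^2|\le\tfrac1{10}\max\{M^{-2},(x/\delta)^2\}\quad\text{on }\mathbb D(c,r')\times\mathbb D_{2\delta}.$$
So for $|x|\ge\delta'$, the inverse $\pm\delta\sqrt{F_x}$ of the return map is holomorphic and maps $\mathbb D_{2\delta}$ into itself. Therefore all chains continue.

A branch for $\delta'$ is a branch $\phi_x$ with $|x|<\delta'$, possibly composed with the inverse of a chain. This gives the required bound for $\delta'$. The estimate for $L$ follows from (5.1) and Cauchy's inequality. ∎ (Lemma 5.1)

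Now let $\delta=\delta_k^+$, and let $r$ be a radius with $\kappa=1/100$. Here $\phi_0=h_k^{-1}$ and $\omega_0=(1+o(1))/Q$. Use the parameter $u=-\Lambda_k^2L(\delta)(c'-c)$, so that $|u|=Q^2|c'-c|/(100r)$. In the coordinate $z=\Lambda_kx$, the inverse of the short return is $z\mapsto\pm\sqrt{\Psi(u,z)}$, where $\Psi(u,z)=Q^2F_0(c',z/\Lambda_k)$. By (5.1) and Cauchy's inequality,
$$\Psi(0,z)=z-a_k+o(1),\qquad\partial_u\Psi=-1+O(Q^{-1/3})\qquad\text{for }|u|\le Q,\ |z|<2Q.\tag{5.2}$$

**Lemma 5.2.** *There is a radius $r'$ for $\delta_k^-$ with $r/(C_MN_k^3)\le r'\le r/N_k^3$. The centers of all chains continue over $\mathbb D(c,r')$ with values in $\mathbb D_{2\delta}$. Moreover*
$$N_k^3/C_M\le|L(\delta_k^-)/L(\delta_k^+)|\le C_MN_k^3 .$$

*Proof.* By (3.2) and (5.1), the inverse of a long return continues on all of $|z|<2Q$. Its image lies within $C|u|+o(1)$ of the real starting point. It remains to continue strings $z_0,\dots,z_l$ of short returns.

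In the high case the inverse branches along such a string contract exponentially and stay at a definite distance from $0$. So they persist for $|u|\le1/C_M$, and they move by at most $C_M|u|$.

In the low case the string is followed by a long return. Let $z_i'$ be the backward orbit of a point $z_l'$ for the parameter $u$, and let $\Delta_i=\tilde g_k(z_i)-z_i$. The logarithms of the derivatives along the string change by at most $C_M(\sum|z_i'-z_i|+l|u|)$. As long as this is less than $1$, the Channel Lemma gives
$$|z_i'-z_i|\le C_M\Delta_i\,(N_k^3|u|+|z_l'-z_l|).$$
Since $\sum\Delta_i\le C_M$, the estimate persists for $N_k^3|u|+|z_l'-z_l|\le1/C_M$.

So all chains continue for $|u|\le1/(C_MN_k^3)$, and they move by at most $C_MN_k^3|u|+o(1)$. This gives $r'$.

The ratio $-L(\delta_k^-)/L(\delta_k^+)$ is the derivative at $u=0$ of $\Psi(u,z_1(u))$, where $z_1(u)$ is the center of the chain leading from $g_k(0)$ to $B_{\delta_k^-}$. Let $z_1,\dots,z_l$ be its orbit up to the start of the first long return. By (3.2), (5.1) and Cauchy's inequality, $|\partial_uz_l|\le CQ^{-1/2}+o(N_k^3)$. Differentiating $z_i^2=\Psi(u,z_{i+1})$ and using (5.2), we obtain
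$$\frac{L(\delta_k^-)}{L(\delta_k^+)}=\sum_{i=1}^l\frac{1+O(Q^{-1/3})}{D\tilde g_k^{\,i-1}(z_1)}+o(N_k^3).$$
In the low case all terms are positive, and by the Channel Lemma the sum is comparable to $N_k^3$. In the high case $|z_i|\ge2-o(1)$, so the sum lies between $1/2$ and $2$. ∎ (Lemma 5.2)

To start the induction we use the parapuzzle. The statement below combines [L3, §§3–5] with the growth of moduli in [L2, Theorem III]. For finitely renormalizable maps it is applied, as in [L3], to the quadratic-like family of the last renormalization.

**Theorem (Lyubich).** *For large $k$ there is a Jordan domain $\Delta\ni c$, together with uniformly bounded puzzle pieces $\mathbf T(c')\supset\mathbf V(c')\ni0$ whose boundaries move holomorphically over $\Delta$, with the following properties.*

1) *The real traces of the pieces at $c'=c$ are $T_k$ and $V_k$.*
2) *The inverses of $h_k$ and of the non-central branches of $R_k$ continue as univalent maps on $\mathbf T(c')$. The latter take values in $\mathbf T(c')$.*
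3) *The point $\xi(c')=f_{c'}^{q_k}(0)$ is a proper section of $\mathbf T(c')$ with winding number one.*
4) *The modulus of $\mathbf T(c')\setminus\overline{\mathbf V(c')}$ tends to infinity with $k$, uniformly on $\Delta$.*

**Lemma 5.3.** *For every large singular $k$ there is a radius for $\delta_k^+$ with $\kappa=1/100$.*

*Proof.* Let $v(c')$ be the motion of the point $v_k$. By 4), $\mathbf T(c')$ contains the disc of radius $R|v(c')|$ about $0$, with $R\to\infty$. By 3) and the argument principle, $\xi/v$ has a univalent inverse on $\mathbb D_2$; compare [ALS, §2].

Since $(\lambda_kv_k)^2=(1+o(1))\lambda_kt_k$, Corollary 2.4 shows that $|\xi/v|<s_k^{-2}$ on the parameter region $|\Lambda_k\xi|\le Q^2$. Let $\phi$ be the inverse branch of a first return to $V_k$, with the fold removed. Apply the Harnack Lemma to the non-vanishing functions $v$, $\phi'(0)$ and, if $\phi\ne\phi_0$, $\phi(0)-\phi_0(0)$. On our region each of them changes by a factor $1+o(1)$, or stays below $\lambda_k^{-10}$. Moreover $\xi$ is almost affine in $c'$ there, and each $\phi$ is almost affine on $\mathbb D_{2v_k}$. Thus for $\zeta\in\mathbb D_{2v_k}$
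$$\phi_{0,c'}(\zeta)-c'=(1+o(1))\,\frac{\zeta-\xi(c')}{\Lambda_k}.$$
If $x\in V_k$ returns by a branch $\phi\ne\phi_0$, then $x^2\ge v_k/(2\lambda_k)$, and $|\phi'(0)|t_k\le Cx^2$ by the Koebe Lemma. So $\phi_{c'}(\zeta)-c'=(1+o(1))x^2$.

Choose $r$ with $\kappa=1/100$. Then $|\Lambda_k\xi-a_k|\le Q^2/50$ on $\mathbb D(c,r)$. Take an orbit which returns to the box, and follow its intermediate visits $z_i$ to $V_k$ backwards. They satisfy $|z_i|\ge Q$. The two formulas show inductively that their continuations satisfy $|z_i'-z_i|\le|z_i|/10$. The first formula then gives $|F_x|\le2$. ∎ (Lemma 5.3)

Start at such a level and descend the ladder, shrinking $r$ whenever $\kappa$ exceeds $1/100$. If $\kappa=1/100$, then (3.1) and Lemma 5.1 show that a regular step keeps this value and changes $|L|$ by at most a factor $2$.

After a singular step we have $\kappa\ge1/C_M$ and, by (3.2), $\omega_0=o(1)$. A regular step multiplies $\omega_0$ by at most $CM$. So in the following steps $|L|$ again changes by at most a factor $2$, while $\kappa$ at least doubles until it is back at $1/100$. This happens before the next singular step.

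We obtain radii $r(\delta)$ at all smaller scales, and for singular $k$
$$\big|\log|L(\delta_k^+)|-3P_{k-1}\big|\le\eta s_k.\tag{5.3}$$

## 6. Counting Critical Itineraries

**Lemma 6.1.** *Let $\mathbb D(c_0,r)$ be a disc with real center, and let $\mathcal W$ be a set of finite sign sequences. Suppose that for each $w\in\mathcal W$ the following hold.*

1) *The preimage $y_w$ of $0$ with itinerary $w$ continues over the disc, with $|y_w|\le2\delta$ and without hitting $0$ earlier.*
2) *At some real parameter $c_w\in\mathbb D(c_0,r/M)$, the iterate $f^{|w|}$ maps a neighborhood of $y_w$ diffeomorphically onto $B_b$, and $|Df^{|w|}(y_w)|\le X$.*

*Then $\#\mathcal W\le2(16X\delta/b)^{1+3/M}$.*

*Proof.* Let $w\ne w'$ and $|w|\ge|w'|$. At $c_w$ the neighborhood in 2) contains neither $0$ nor $y_{w'}$. So $|y_w|$ and $|y_w-y_{w'}|$ are at least $b/(4X)$ there. The function $y_w-y_{w'}$ has no zeros. By the Harnack Lemma, its modulus at $c_0$ is at least $4\delta(16X\delta/b)^{-1-3/M}$. ∎ (Lemma 6.1)

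Put $\sigma_k=2s_k+3P_{k-1}+\log(1/\epsilon_k)$.

**Proposition 6.2.** *Let $D>0$. Consider the recurrent $c\in\mathcal I$ such that*
$$|a_k|\le3\quad\text{and}\quad\log\Omega_k+P_{k-1}<D\sigma_k\tag{6.1}$$
*for infinitely many $k$. They form a set of Hausdorff dimension at most $D$.*

*Proof.* Fix $M$. The *word* of $c$ at scale $\delta$ is the sequence of signs of the critical orbit before its first return to $B_\delta$. Split our set into countably many parts, on each of which the starting scale of Section 5, the word at that scale, and all constants and thresholds are the same. We work in one part.

Call a step $\delta\to\delta'$ *active* if the word changes. All singular steps are active. In an active step the word is extended by a chain. Cut this chain at the next closest return into two chains, the second possibly empty. Let $X_1$ and $X_2$ be the absolute values of their derivatives at their centers. By the Koebe Lemma, the step multiplies $1/|\phi_0'(0)|$ by $X_1X_2$, up to a factor $C$. By (3.1) and (3.2) this multiplier is at least $K$. So there are at most $s_k/M$ active steps above $\delta_k^+$.

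Fix a large integer $n$, and consider the pairs $(c,k)$ satisfying (6.1) with $\lfloor\sigma_k\rfloor=n$. For each active step, up to and including the one at $\delta_k^+$, record the following.

- The two scales of the step, and the integer parts of the logarithms of $r(\delta)$ and $|\phi_0'(0)|$.
- For all steps but the last, the integer parts of $\log X_1$ and $\log X_2$.
- For a singular step of level $j$, its type and $\lfloor\log N_j\rfloor$.
- For the last step, $\lfloor\log\epsilon_k\rfloor$.

After taking differences in the monotone sequences, these *data* consist of at most $Cn/M$ integers whose absolute values add up to at most $Cn$. So there are at most $e^{\eta n}$ possible data. Fix one.

*Parameters with a common word.* At a real zero $c_0$ of $F_0(\cdot,0)$, the critical point is periodic with the given word. Such a parameter is unique, [MT].

Before a regular step, $|F_0(c,0)|\le C\omega_0$, so there is such a zero with $|c-c_0|\le C\omega_0r/\kappa\le r/K$. Thus all our parameters with this word lie in the central $1/M$ part of one disc over which their chains continue.

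Before a singular step of level $j$, (5.2) gives a zero with $|u|\le2|a_j|$. When $|a_j|\le3$ we can say more. In the low case $\min_{0\le z\le1}(z^2-\Psi(u,z))$ is comparable to $\epsilon_j$, and by (5.2) it increases in $u$ with slope at least $1/2$. In the high case (5.2) shows that the critical value moves with speed close to $1$, and $\beta_j$ with speed less than $1/2$. In both cases:

$(*)$ the parameters with a common word, common data and comparable $\epsilon_j$ lie in an interval of $u$-length $C_M\epsilon_j$.

So by Lemma 5.2 they fall into at most $C_MN_j$ groups, and Lemma 6.1 applies to each group.

*The number of words.* Let $\delta''$ be the lower scale of the preceding active step, or the starting scale if there is none. By Lemma 2.2, we may apply Lemma 6.1 to the first chain with $b=\delta''/2$. We apply it to the second chain with $b=\delta'$. So in a regular active step a word has at most
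$$CM^3\,(X_1X_2\,\delta'/\delta'')^{1+3/M}$$
extensions. In a singular step the factor $CM^3$ is replaced by $C_MN_j$.

The product over all active steps above $\delta_k^+$ telescopes, and the last $\delta'$ is at most $2d_k$. So the number of words at scale $\delta_k^+$ is at most
$$\exp(\log\Omega_k+P_{k-1}+\eta n)\le e^{(D+\eta)n}.$$

By $(*)$ and (5.3), each of these words accounts for an interval of length at most $C_M\epsilon_k/(\lambda_k^2|L(\delta_k^+)|)\le e^{-(1-\eta)n}$. Every parameter of our part is covered for infinitely many $n$. So the dimension is at most $(D+\eta)/(1-\eta)$. Let $M\to\infty$. ∎ (Proposition 6.2)

*Proof of Theorem A (upper bound).* Let $1/4<D<1/3$ and $\theta=(1-2D)/(2D)<1$. Let $c\in\mathcal I$ be recurrent and outside the set of Proposition 6.2. We show that (2.3) holds, so that $c\in\mathcal M$.

Let $j<k$ be large, with $|a_j|\le3$ and $|a_k|\le3$. Then $d_k\le3/\lambda_j$, and the failure of (6.1) gives
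$$\tfrac12\log\frac1{\epsilon_k}\le\theta s_k-\frac{s_j}{2D}+\frac{1-3D}{2D}P_{k-1}+C.\tag{6.2}$$

First let $j<k$ be consecutive among the levels with $0<a\le3$. Then $P_{k-1}=P_j$, and (6.2) yields
$$P_k-\theta s_k\le\frac{1-D}{2D}\,(P_j-\theta s_j).$$
The factor is less than $3/2$. So $P_k-\theta s_k\le C_f(3/2)^{p(k)}$, which is $o(s_k)$ by Corollary 2.4. Hence $P_j\le s_j$ for all large $j$.

Now let $j<k$ be consecutive among the levels with $|a|\le3$. Substituting $P_{k-1}=P_j\le s_j$ in (6.2), we get
$$\tfrac12\log\frac1{\epsilon_k}\le\theta s_k-\tfrac32s_j+C\le\theta(s_k-s_j).$$
Summation gives $E_k\le\theta s_k+C_f$. Therefore $\dim_H(\mathcal I\setminus\mathcal M)\le D$. ∎ (Theorem A, upper bound)

## 7. Maps without Physical Measure

We use the mechanism of [HK], with the shortest cascades that work. In this section $\eta>0$ is a fixed small number and $\xi_n(c)=f_c^n(0)$.

Let $p>1/\eta$ be large and even. A *block* is a sequence of $p$ signs beginning with $-,-,+,-$. For $c=-2$, and hence for nearby $c$, each block defines an inverse branch of $f^p$ which maps $(-3/2,3/2)$ into $(-4/5,-1/3)$. On $[-1,1]$ the modulus of its derivative lies between $2^{-p-1}$ and $2^{-p+1}$. The orbits along these branches avoid a fixed neighborhood of $0$.

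For $i=0,1$ let $\mathcal A_i$ be the set of blocks with exactly $p/2+i$ minus signs. Each $\mathcal A_i$ has at least $2^{(1-\eta)p}$ elements. Choose a continuous function $\varphi$ which agrees with $1_{\{x<0\}}$ along these orbits.

A closed parameter interval $J$ is an *escape interval* with time $n$ if $\xi_1,\dots,\xi_n$ have no zeros on $J$ and $|\xi_n|$ maps $J$ onto $[1/4,1]$. There are escape intervals arbitrarily close to $-2$.

Given $J$, an index $i$ and a large $l$, put
$$\Lambda=2^{pl},\qquad N=\lceil\Lambda^{1+2\eta}\rceil,\qquad q=n+pl.$$
Below, $C_J$ is independent of $l$. For $w\in\mathcal A_i^l$ choose an interval $J_w\subset J$ on which $-|\xi_n|$ follows $w$ and $\xi_q$ runs across $[-1,1]$. On $J_w$, the iterate $f^{q-1}$ maps a neighborhood of $c$ diffeomorphically onto $(-3/2,3/2)$, and $\lambda=|Df^{q-1}(c)|$ satisfies
$$\Lambda^{1-\eta}/C_J\le\lambda\le C_J\Lambda^{1+\eta}.$$
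After rescaling, $g=f^q$ is close to $z^2+a$, and $a$ runs from $\lambda$ to $-\lambda$.

Starting from the end where $a>0$, we reach a first parameter at which $g$ has a fixed point near $0$. The escape time of $0$ tends to infinity there. So for each $N\le m<2N$ there is an escape interval $J_{w,m}\subset J_w$ with time $mq$, on which $|g(0)|<|g^2(0)|<\dots<|g^m(0)|$. These intervals are disjoint, and on them $\min(\tilde g(z)-z)$ is comparable to $N^{-2}$.

We have $|\partial_cg|\le C_J\lambda$. After leaving $|z|\le3$, the orbit of $0$ takes $O(\log\log\lambda)$ further steps, with total derivative at most $\lambda(\log\lambda)^C$. So the Channel Lemma gives
$$|\xi_{mq}'|\le C_J\lambda^2N^3(\log\lambda)^C\le\Lambda^{5+9\eta}\quad\text{on }J_{w,m}.\tag{7.1}$$

**Lemma 7.1.** *Let $l$ be large and $c\in J_{w,m}$. There are a time $t\ge l$ and a set of points $x$ of relative measure at least $1/100$ for which*
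$$\Big|\frac1t\sum_{j<t}\varphi(f^j(x))-\Big(\frac12+\frac ip\Big)\Big|<\frac1{4p}.$$

*Proof.* As $l\to\infty$, these parameters accumulate on a compact set of maps with non-recurrent critical point and only repelling cycles. By compactness we may work near one of them. Choose a nice interval $T$ bounded by strictly preperiodic points, and a larger interval $B_d$ which the orbits of $0$ and $\partial T$ avoid at positive times. For our parameters $g$ is the central branch of the return map to $T$. By Mañé's Theorem, the times of landing in $T$ and of non-central return have uniform exponential tails.

Let $T^j$ be the last interval of the cascade which contains $B_{3/\lambda}$. Then $j=O(\log l)$ and $T^j\subset B_{10/\lambda}$. Define $G$ on $T\setminus T^j$ as in Section 2. By the proof of Lemma 2.1, its iterated branches extend onto $B_d$, so they have bounded distortion.

Each step of $G$ therefore lands in $T^j$ with conditional probability at least $1/(C_J\lambda)$. As $g$ expands outside $T^j$, a step lasts more than $l^2$ iterates of $f$ with conditional probability at most $C_Je^{-l^2/C_J}$. So, apart from a set whose measure tends to $0$, all points land in $T^j$ within $2\lambda l^3=o(N)$ iterates.

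The landing branches extend onto $T$ and are almost affine. So at least $1/50$ of these points land in $B_{1/(4\lambda)}$. Such a point then repeats the itinerary of the first $q$ iterates of $0$ at least $N/C$ times. Take $t=q\lfloor N/C\rfloor$. ∎ (Lemma 7.1)

*Proof of Theorem A (lower bound).* Iterate the construction, alternating $i$ between generations. Use the same $l$ for all intervals of one generation, and let $l$ grow sufficiently fast. Let $\mathcal C$ be the resulting Cantor set. For $c\in\mathcal C$, Lemma 7.1 shows that the Birkhoff averages of $\varphi$ do not converge in measure to a constant. So $\mathcal C\subset\mathcal E$.

Let $\mu$ be the probability measure on $\mathcal C$ which divides mass equally among the $J_{w,m}$. Let $\Xi$ be the bound (7.1) for one generation, and $\Xi'=\Lambda^{5+9\eta}$ the bound for the next. The intervals of the next generation have length at least $1/(2\Xi')$ and mass at most $\Lambda^{-2}\le\Xi'^{-1/3}$. The same holds for the current generation, with $\Xi$.

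Let $U$ be an interval of length $r\in[1/\Xi',1/\Xi]$. It meets at most four intervals $J$ of the current generation. Suppose $w$ and $w'$ first differ in the $j$-th block. Their phase cylinders move with bounded speed and are at distance at least $2^{-(p+1)j}/C_p$. Hence
$$\operatorname{dist}(J_w,J_{w'})\ge2^{-(p+1)j}/(C_p\Xi).$$
So if $U$ meets more than one $J_w$ in $J$, then
$$\mu(U\cap J)\le C_p\Xi^{-1/3}(r\Xi)^{1/2}\le C_pr^{1/3}.$$
If it meets only one, then
$$\mu(U\cap J)\le C\Lambda^{-1+\eta}\min\{1,\,r\Lambda^{4+7\eta}\}\le Cr^{(1-\eta)/(4+7\eta)}.$$
By the mass distribution principle, $\dim_H\mathcal E\ge(1-\eta)/(4+7\eta)$. Let $\eta\to0$. ∎ (Theorem A)

*Proof of Theorem B (sharpness).* For $c\in\mathcal C$, all but finitely many closest return times of $0$ are the times $q$ of the construction. Each $q_k$ is a closest return time. So all late cascades are low, with $m_k\le2N$. Since $l$ grows fast, the upper limit in Theorem B is at most $(1+2\eta)/(1-\eta)$, although $c\notin\mathcal M$. ∎ (Theorem B)

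## 8. Appendix

The real tools below can be found in [MS].

An open symmetric interval $T\ni0$ is *nice* if the orbit of $\partial T$ never enters $T$. Its *pullbacks*, the components of $f^{-n}(T)$, are then nested or disjoint. The non-central branches of its first return map are diffeomorphisms onto $T$.

**Schwarz Lemma.** *If $f^n:U\to U'$ is a diffeomorphism of intervals, it does not decrease the hyperbolic metric. On $(a,b)$ this metric is $(b-a)\,dx/((x-a)(b-x))$.*

**Koebe Lemma.** *The inverse of such a diffeomorphism extends univalently to $\mathbb C\setminus(\mathbb R\setminus U')$. A univalent map $\phi$ on $\mathbb D_R$ satisfies $\phi'(z)=\phi'(0)(1+O(|z|/R))$ and has bounded distortion on $\mathbb D_{R/2}$. Its image contains $\mathbb D(\phi(0),R|\phi'(0)|/4)$.*

**Mañé's Theorem.** *Suppose all cycles of $f$ are repelling. Then orbit segments which avoid a given neighborhood of $0$ expand exponentially. The points which avoid it for $n$ iterates have exponentially small measure. Both estimates persist for nearby maps.*

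**Harnack Lemma.** *If $F$ is holomorphic on $\mathbb D_1$ and $0<|F|<A$, then*
$$\frac{1-|z|}{1+|z|}\le\frac{\log(A/|F(z)|)}{\log(A/|F(0)|)}\le\frac{1+|z|}{1-|z|}.$$
*Moreover $|\log(F(z)/F(0))|\le4|z|\log(A/|F(0)|)$ for $|z|\le1/2$.*

**Channel Lemma.** *Let $\tilde g$ be $C^2$-close to $z^2+a$ on $[0,Q]$, with $\epsilon=\min(\tilde g(z)-z)>0$, and let $N=\max\{1,\epsilon^{-1/2}\}$. Let $1/5\le z_1<\dots<z_l<Q$ be an orbit, and put $\Delta_i=\tilde g(z_i)-z_i$. Then, up to factors depending only on $Q$ and a bound for $a$,*
$$D\tilde g^{\,j-i}(z_i)\asymp\Delta_j/\Delta_i,\qquad l\lesssim N,\qquad\sum\Delta_i\lesssim1,\qquad\sum1/\Delta_i\lesssim N^3.$$
*The bounds $N$ and $N^3$ are attained by orbits which cross $[0.4,0.6]$.*

Indeed, the intervals $[z_i,z_{i+1}]$ have disjoint interiors, which bounds the distortion. For small $\epsilon$ we have $\Delta_i\asymp\epsilon+(z_i-z_*)^2$, where $z_*$ is the point at which the minimum is attained.

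*Usage of constants.* The letter $C$ denotes absolute constants, and $C_M$ constants depending only on $M$. The constants $C_f$ may also depend on the map. A term $o(1)$ tends to $0$ as $k\to\infty$, with $M$ and the map fixed. In Sections 3–6, $\eta$ denotes positive quantities which depend only on $M$ and tend to $0$ as $M\to\infty$.

## References

[ALS] A. Avila, M. Lyubich, W. Shen, *Parapuzzle of the Multibrot set and typical dynamics of unimodal maps*, J. Eur. Math. Soc. **13** (2011), 27–56.

[AM] A. Avila, C. G. Moreira, *Statistical properties of unimodal maps: the quadratic family*, Ann. of Math. **161** (2005), 831–881.

[BL] A. Blokh, M. Lyubich, *Measurable dynamics of S-unimodal maps of the interval*, Ann. Sci. École Norm. Sup. **24** (1991), 545–573.

[Br] H. Bruin, *Topological conditions for the existence of invariant measures for unimodal maps*, Ergodic Theory Dynam. Systems **14** (1994), 433–451.

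[BRSS] H. Bruin, J. Rivera-Letelier, W. Shen, S. van Strien, *Large derivatives, backward contraction and invariant densities for interval maps*, Invent. Math. **172** (2008), 509–533.

[BSS] H. Bruin, W. Shen, S. van Strien, *Invariant measures exist without a growth condition*, Commun. Math. Phys. **241** (2003), 287–306.

[HK] F. Hofbauer, G. Keller, *Quadratic maps without asymptotic measure*, Commun. Math. Phys. **127** (1990), 319–337.

[HO] B. Hunt, E. Ott, *Structure in the parameter dependence of order and chaos for the quadratic map*, J. Phys. A **30** (1997), 7067–7076.

[Jo] S. Johnson, *Singular measures without restrictive intervals*, Commun. Math. Phys. **110** (1987), 185–190.

[L1] M. Lyubich, *Combinatorics, geometry and attractors of quasi-quadratic maps*, Ann. of Math. **140** (1994), 347–404.

[L2] M. Lyubich, *Dynamics of quadratic polynomials, I–II*, Acta Math. **178** (1997), 185–297.

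[L3] M. Lyubich, *Dynamics of quadratic polynomials, III. Parapuzzle and SBR measures*, Astérisque **261** (2000), 173–200.

[L4] M. Lyubich, *Almost every real quadratic map is either regular or stochastic*, Ann. of Math. **156** (2002), 1–78.

[L5] M. Lyubich, *How big is the set of infinitely renormalizable quadratics?*, Amer. Math. Soc. Transl. (2) **184** (1998), 131–143.

[Mi] M. Misiurewicz, *Absolutely continuous measures for certain maps of an interval*, Publ. Math. IHÉS **53** (1981), 17–51.

[MN] M. Martens, T. Nowicki, *Invariant measures for typical quadratic maps*, Stony Brook IMS preprint 1996/6; Astérisque **261** (2000), 239–252.

[MS] W. de Melo, S. van Strien, *One-Dimensional Dynamics*, Springer-Verlag, 1993.

[MT] J. Milnor, W. Thurston, *On iterated maps of the interval*, Lecture Notes in Math. **1342** (1988), 465–563.

[O] J. Olivares-Vinales, *Absolutely continuous invariant measures and the Collet–Eckmann condition for long-branched Sturmian unimodal maps*, arXiv:2608.10655.

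[RL] J. Rivera-Letelier, *A connecting lemma for rational maps satisfying a no-growth condition*, Ergodic Theory Dynam. Systems **27** (2007), 595–636.
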